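\documentclass{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\fin}{{\rm fin}}
\newcommand{\diag}{{\rm diag}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\g}{\mathsf{g}}
\newcommand{\sumh}{\sideset{}{^h}\sum}

\begin{document}

\title[Twisted moments and Shalika periods]{Twisted moments of ${\rm GL}(4)\times{\rm GL}(2)$ $L$-functions and Shalika periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Spectral reciprocity, moments of $L$-functions, Shalika periods, non-vanishing}
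\subjclass[2020]{Primary: 11M41, 11F66, 11F72}

\begin{abstract}
Let $\Pi$ be an automorphic representation of $\GL(4)$ over $\Q$ of any conductor, cuspidal or not. We convert the average of $L(s,\Pi\times f)\lambda_f(\ell)$ over forms of level $q$ into a spectral sum in which $\ell$ is the level and $q$ is the twist. Blomer and Khan proved such a formula when $\Pi$ is an isobaric sum of type $3+1$. For cuspidal $\Pi$ we obtain asymptotic formulae with power saving for the first moment in the level and weight aspects, and a power lower bound for the number of non-zero central values.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Spectral reciprocity}
A reciprocity law lets two unrelated moduli change places. Blomer and Khan \cite{BK} found such a law in the spectrum of the groups $\Gamma_0(q)$. For an automorphic form $F$ on ${\rm SL}_3(\Z)$, they showed that the average of $L(s_1,F\times f)L(s_2,f)\lambda_f(\ell)$ over the forms $f$ of level $q$ equals, up to main terms, an average of the same kind with $q$ and $\ell$ interchanged. This product is the Rankin--Selberg $L$-function of $f$ and an isobaric sum of type $3+1$ on $\GL(4)$. Their proof depends on the factorization, since Voronoi summation is applied to the $\GL(3)$ part alone.

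We show that no factorization is needed. For an automorphic representation $\Pi$ of $\GL(4)$, which may be cuspidal, we prove an identity of the shape
$$\sum_{f\text{ of level }q}L(s,\Pi\times f)\lambda_f(\ell)\rightsquigarrow\sum_{\pi\text{ of level }\ell}\mathcal{P}(\Pi,\pi)L(s',\pi)\lambda_\pi(q),\qquad s'=2s-\tfrac12,$$
where $\mathcal{P}(\Pi,\pi)$ is a Shalika period.

Throughout, $\Pi$ is an isobaric sum of unitary cuspidal representations over $\Q$, of total degree $4$, with conductor $N$ and central character $\omega$. After a shift in $s$ we may assume that $\omega$ is a Dirichlet character modulo $N$. Write $L(s,\Pi)=\prod_p\prod_{j=1}^4(1-\alpha_j(p)p^{-s})^{-1}$. Let $A(n,d)$ be the multiplicative function for which $A(p^a,p^b)$ is the Schur polynomial of the partition $(a+b,b)$ in $\alpha_1(p),\dots,\alpha_4(p)$, and put
$$D_\ell(s,\Pi)=\frac{1}{\ell^{s}}\sum_{d}\frac{A(\ell,d)}{d^{2s}}.$$
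Up to Euler factors at $p\mid\ell N$ this is $L(2s,\wedge^2\Pi)/L(4s,\omega)$. If $f$ is a holomorphic newform of weight $k$ for $\Gamma_0(q)$, where $q=1$ or $q\nmid N$ is prime, then
\begin{equation}\label{FE}
L(s,\Pi\times f)=\gamma_k(s)\,\omega(q)q^{2-4s}L(1-s,\widetilde\Pi\times f).
\end{equation}
The factor $\gamma_k(s)=\gamma(s,\Pi_\infty\times f_\infty)\prod_{p\mid N}\epsilon(s,\Pi_p)^2$ depends only on $\Pi$ and $k$.

We write $\int_{(M,\omega)}\cdots d\pi$ for the sum over the cuspidal representations of $\GL(2)$ with central character $\omega$ and conductor dividing $M$, plus the integral over the unitary Eisenstein series with these data. Let $\hh=(h,h^{\rm hol})$ be a weight function on the spectral parameters and the holomorphic weights. For $(q,\ell N)=1$ the two sides of our formula are
\begin{align}
\mathcal{M}_{q,\ell}(s;\hh)&=\int_{(q,1)}L(s,\Pi\times f)\,\lambda_f(\ell)\,w_q(s,f)\,\hh(f)\,df,\label{moment}\\
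\mathcal{M}^\vee_{\ell,q}(s;\hh)&=\int_{(\ell N,\omega)}\mathcal{P}_\ell(\pi;s,\hh)\,L(s',\pi)\frac{\Lambda_\pi(q;s')}{q^{s'}}\,d\pi.\label{dual}
\end{align}
Here $\Lambda_\pi(q;z)=\sum_{ab=q}\mu(a)\omega(a)a^{-z}\lambda_\pi(b)$, and $w_q(s,f)$ is the harmonic weight of $f$, corrected at the oldforms. This weight, the total mass $\mathscr{N}\hh$ and the notion of an admissible function of order $B$ are defined in Section \ref{kuz}. The function $\hh_k$ that selects the weight $k$ and has total mass $1$ is admissible of order $k-1$. Finally put
$$e_q(s)=\frac1q\sum_{abc=q}\mu(a)\omega(ab)a^{2-4s}b^{3-4s},$$
and let $\vartheta\leq 7/64$ be an admissible exponent towards the Ramanujan--Selberg conjecture for $\GL(2)$ \cite[Appendix 2]{Ki}.

\begin{theorem}\label{thm1}
Let $\hh$ be admissible of order $B$, where $B=3$ if $\Pi$ is cuspidal, and $B$ is sufficiently large in terms of $\Pi$ otherwise. Let $(q,\ell N)=1$ and $1/2\leq\sigma=\Re s<3/4$. Then
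\begin{equation}\label{formula}
\mathcal{M}_{q,\ell}(s;\hh)=\mathcal{N}_{q,\ell}(s;\hh)+\mathcal{M}^\vee_{\ell,q}(s;\hh).
\end{equation}
The periods $\mathcal{P}_\ell$ are given by \eqref{defP} and do not depend on $q$. The dual moment converges absolutely and is $O_\ell(q^{1/2-2\sigma+\vartheta+\varepsilon})$. The main term is given by \eqref{general-main}.

If $\Pi$ is cuspidal, then
\begin{equation}\label{main}
\mathcal{N}_{q,\ell}(s;\hh)=\mathscr{N}\hh\cdot D_\ell(s,\Pi)+e_q(s)\mathcal{R}_\ell(s;\hh).
\end{equation}
The polar term $\mathcal{R}_\ell$ is independent of $q$, and equals $\gamma_k(s)D_\ell(1-s,\widetilde\Pi)$ for $\hh=\hh_k$, $k\geq4$. Moreover, for $L\geq1$ we have
\begin{equation}\label{dualbound}
\sum_{\ell\leq L,\ (\ell,q)=1}|\mathcal{M}^\vee_{\ell,q}(s;\hh)|^2\ll(qL)^\varepsilon L^{1+2\sigma}q^{1-4\sigma+2\vartheta}.
\end{equation}
\end{theorem}

At a pole of the individual terms, \eqref{main} is understood as a limit. For cuspidal $\Pi$ the formula also holds in $3/4<\sigma<1$, and there the polar term is absent.

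The new case is the cuspidal one. Formulae for type $3+1$ and its degenerations are due to Blomer--Khan \cite{BK}, Nunes \cite{Nu} and Yang \cite{Y1}, and for type $2+2$ we refer to \cite{AK,Zac,HY,Y2}. For cuspidal $\Pi$ of conductor $1$, Blomer, Li and Miller \cite{BLM} proved a reciprocity formula for the level one moment twisted by the parity of $f$. They explain that without this twist the Kuznetsov and Voronoi formulae run into a ``deadlock'', so that the moment could not be evaluated. See also the survey in the introduction of \cite{JN}.

Two facts, neither of which we use, clarify the shape of \eqref{dual}. The period $\mathcal{P}_\ell$ is a Bessel period for a group isogenous to ${\rm SO}(6)\times{\rm SO}(3)$. For $\Pi=F|\cdot|^a\boxplus|\cdot|^{-3a}$ such a period unfolds to a Rankin--Selberg integral for $L(1/2-2a,F\times\pi)$, cf.\ \cite{GPR}, and one is back at the dual moment of \cite{BK}. For cuspidal $\Pi$ its square is expected to be proportional to $L(1/2,\wedge^2\Pi\times\tilde\pi)$, see \cite{GGP,CG}.

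\subsection{Applications}
In this subsection $\Pi$ is cuspidal. Let $\mathcal{B}_k^*(q)$ be the set of newforms of even weight $k$ for $\Gamma_0(q)$, and let $\sum^h$ indicate the weights $\Gamma(k-1)(4\pi)^{1-k}\|f\|^{-2}$. The large sieve bounds the harmonic average of $L(1/2,\Pi\times f)$ by $q^{1/2+\varepsilon}$, and we are not aware of an earlier improvement for general $\Pi$.

\begin{theorem}\label{thm2}
Let $k\geq4$ and $\Re s=1/2$, let $q\nmid N$ be prime and let $(\ell,q)=1$. Then
$$\sumh_{f\in\mathcal{B}_k^*(q)}L(s,\Pi\times f)\lambda_f(\ell)=D_\ell(s,\Pi)+\gamma_k(s)\omega(q)q^{2-4s}D_\ell(1-s,\widetilde\Pi)+E_\ell,$$
where $\sum_{\ell\leq L,\,(\ell,q)=1}|E_\ell|^2\ll(qL)^\varepsilon L^2q^{-1+2\vartheta}$ for all $L\geq1$. In particular $E_1\ll q^{-1/2+\vartheta+\varepsilon}$.
\end{theorem}

For $\vartheta=0$ the bound for $E_1$ is square-root cancellation in the family. In mean square over $\ell$ the error has size $\ell^{1/2}q^{-1/2+\vartheta}$, as in the twisted fourth moment \cite[Theorem 2]{BK}. The method also resolves the holomorphic analogue of the deadlock in \cite{BLM}.

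\begin{theorem}\label{thm3}
Let $u\in C_c^\infty((0,\infty))$, and let $K$ be large. Then
$$\sum_{k\in2\N}u\Big(\frac{k-1}{K}\Big)\Big(\sumh_{f\in\mathcal{B}_k^*(1)}L(\tfrac12,\Pi\times f)-\lim_{s\to1/2}\big(D_1(s,\Pi)+\gamma_k(s)D_1(1-s,\widetilde\Pi)\big)\Big)\ll K^{2\vartheta+\varepsilon}.$$
If $N=1$, the bound is $O(K^\varepsilon)$.
\end{theorem}

For self-dual $\Pi$ of conductor $1$, it is shown in \cite{BLM} that $L(1/2,\Pi\times f)\neq0$ for $\gg\log\log T$ Maa{\ss} forms of spectral parameter at most $T$. In the level aspect we obtain a power.

\begin{theorem}\label{thm4}
Let $\Pi$ be self-dual and $k\geq4$. Let $q$ be a sufficiently large prime for which the root number $\gamma_k(1/2)\omega(q)$ is $+1$. Then $L(1/2,\Pi\times f)\neq0$ for $\gg q^{(1-2\vartheta)/3-\varepsilon}$ forms $f\in\mathcal{B}_k^*(q)$. In particular this holds for $\gg q^{25/96-\varepsilon}$ forms.
\end{theorem}

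If the root number is $-1$, all these values vanish.

Some natural questions remain open. Weight $2$ is excluded, because our estimates then just fail to give absolute convergence of the dual moment. For an individual $\ell$ we only get $E_\ell\ll\ell^{1+\varepsilon}q^{-1/2+\vartheta+\varepsilon}$. The dual weights are defined through test vectors, whereas \cite{BK} gives an explicit integral transform, and we evaluate $\mathcal{R}_\ell$ in closed form only for holomorphic weights.

\subsection{The methods}
The Kuznetsov formula leads to the sums
\begin{equation}\label{defS}
\mathcal{S}_\ell(m;V)=\sum_{dc=m}\frac1c\sum_{n\geq1}A(n,d)S(n,\ell,c)V\Big(\frac{n\ell}{c^2}\Big),
\end{equation}
where $m$ runs over the multiples of $q$. Voronoi summation returns a sum of the same shape and length, and we do not use it. Our main observation is that the numbers $m^{-1/2}\mathcal{S}_\ell(m;V)$, $m\in\N$, are the Fourier coefficients of an automorphic function on $\GL(2)$ of level $\ell N$. This function is the Shalika coefficient of a vector in $\Pi$. We expand it spectrally (Proposition \ref{summation}) and sum over $m$. A single prime $m=p$ already gives
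\begin{equation}\label{sqrt}
\sum_nA(n,1)S(n,1,p)V(n/p^2)\ll p^{3/2+\vartheta+\varepsilon}
\end{equation}
for cuspidal $\Pi$ and $V\in C_c^\infty((0,\infty))$, where Weil's bound yields $p^{5/2}$.

Jacquet and Shalika \cite{JS2} unfolded the constant term of the same function in their work on the exterior square. We need its other Fourier coefficients, and compute them by the standard exchange of roots \cite{JS2,GRS}. The principle of expanding one period in two ways was formulated by Reznikov \cite{Re}, and Kwan \cite{Kw}, Nunes \cite{Nu} and Yang \cite{Y1} derived reciprocity formulae from periods on $\GL(3)$. Sums of the type \eqref{defS} occur in \cite{BLM}, and the condition $q\mid dc$ is borrowed from \cite{BK}. The estimate \eqref{dualbound} comes from a Rankin-type mean value argument. It plays the role of the sixth moment on average over the level in \cite{BHKM}.

\subsection{A roadmap}
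Section \ref{kuz} reduces the moment to the sums \eqref{defS}, and Section \ref{shalika} identifies these sums as Fourier coefficients. Section \ref{vectors} constructs the archimedean vectors, and Section \ref{sum} proves the summation formula. Theorem \ref{thm1} is proved in Section \ref{proof1}, and the applications in Section \ref{proof2}.

\subsection{Notation and conventions}
Implied constants may depend on $\Pi$, $\hh$, $\varepsilon$, and locally uniformly on $s$, except where uniformity in $\hh$ is discussed. We write $\sigma=\Re s$. If $\pi_\infty$ has Casimir eigenvalue $1/4+t^2$, we put $T_\pi=1+|t|$. The character $\psi$ of $\A/\Q$ has $\psi_\infty(x)=e(x)$, and $[U]=U(\Q)\backslash U(\A)$ has volume $1$ for unipotent $U$. We put $a(y)=\diag(y,1)$, $n(t)=\left(\begin{smallmatrix}1&t\\&1\end{smallmatrix}\right)$ and $u_{ij}(x)=1+xE_{ij}$, and $\langle ij,kl,\dots\rangle$ denotes the group generated by the listed root subgroups. Smaller general linear groups are embedded in the upper left corner of $\GL_4$. The group $K_1(M)$ consists of the matrices in $\GL_2(\widehat\Z)$ or $\GL_4(\widehat\Z)$ with last row congruent to $(0,\dots,0,1)$ modulo $M$.

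\section{The Kuznetsov formula}\label{kuz}

\subsection{Admissible functions}
Let $h$ be even, holomorphic and rapidly decaying in a strip $|\Im t|\leq1/2+\varepsilon$, and let $h^{\rm hol}$ be rapidly decaying on $2\N$. Let $\mathcal{A}_q(n,m;\hh)$ be the sum of $\rho_f(n)\overline{\rho_f(m)}\hh(f)$ over an orthonormal basis of the holomorphic, Maa{\ss} and Eisenstein spectrum of $\Gamma_0(q)$, normalized as in \cite[Section 3]{BK}. For $n,m\in\N$ the Kuznetsov and Petersson formulae state that
\begin{equation}\label{kuzformula}
\mathcal{A}_q(n,m;\hh)=\delta_{n,m}\mathscr{N}\hh+\sum_{q\mid c}\frac{S(n,m,c)}{c}H\Big(\frac{\sqrt{nm}}{c}\Big),
\end{equation}
where
\begin{align*}
\mathscr{N}\hh&=\int_\R h(t)t\tanh(\pi t)\frac{dt}{2\pi^2}+\sum_k\frac{k-1}{2\pi^2}h^{\rm hol}(k),\\
H(x)&=\frac i\pi\int_\R\frac{J_{2it}(4\pi x)}{\cosh(\pi t)}h(t)t\,dt+\sum_ki^{-k}\frac{k-1}{\pi}h^{\rm hol}(k)J_{k-1}(4\pi x).
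\end{align*}
We call $\hh$ \emph{admissible of order $B$} if $H$ is smooth and, for all $j\geq0$,
\begin{equation}\label{adm}
\begin{aligned}
&x^jH^{(j)}(x)\ll_jx^B&&(x\leq1),\\
&H(x)=x^{-1/2}\sum_\pm e(\pm2x)H_\pm(x),\qquad x^jH_\pm^{(j)}(x)\ll_j1&&(x\geq1).
\end{aligned}
\end{equation}

The function $\hh_k=(0,\frac{2\pi^2}{k-1}\delta_k)$ has $H(x)=2\pi i^{-k}J_{k-1}(4\pi x)$, so it is admissible of order $k-1$. A pair $(h,0)$ is admissible of order $B$ if $h$ is holomorphic and rapidly decaying in $|\Im t|\leq B/2+1$ and vanishes at the zeros of $\cosh(\pi t)$ in this strip. Indeed, the first line of \eqref{adm} follows from a contour shift. The second follows by stationary phase from the standard representation $H(x)=\int_\R g(r)\cos(4\pi x\cosh r)\,dr$, in which $g$ is a Schwartz function.

\subsection{The moment}
For $\sigma>3$ we define
\begin{equation}\label{defM}
\mathcal{M}_{q,\ell}(s;\hh)=\sum_{n,d}\frac{A(n,d)}{n^sd^{2s}}\mathcal{A}_{q/(q,d)}(n,\ell;\hh).
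\end{equation}
This has the form \eqref{moment}, for the following reason. The coefficients of an oldform attached to $f$ are linear combinations of $\lambda_f(n/\delta)$, $\delta\mid q$. At primes $p\nmid q$, Cauchy's identity therefore turns the sum over $n,d$ into $L_p(s,\Pi\times f)$. The same holds at $p\mid q$ for the part with $p\nmid q/(q,d)$, up to finitely many values of $v_p(d)$. For each fixed $v_p(d)$, the sum over $v_p(n)$ is a polynomial in $p^{-s}$ times $L_p(s,\Pi\times f)$, by the Hecke recursions. We define $w_q(s,f)$ by collecting these factors. It is entire in $s$, of polynomial growth in $T_f$, and equal to $|\rho_f(1)|^2$ if $f$ has conductor exactly $q$. If $\Pi$ is cuspidal, then \eqref{moment} is an entire function of $s$.

We insert \eqref{kuzformula} into \eqref{defM}. The condition $q/(q,d)\mid c$ is equivalent to $q\mid dc$, so
\begin{equation}\label{geom}
\mathcal{M}_{q,\ell}(s;\hh)=\mathscr{N}\hh\cdot D_\ell(s,\Pi)+\ell^s\sum_{q\mid m}\frac{\mathcal{S}_\ell(m;V_s)}{m^{2s}},\qquad V_s(\alpha)=\alpha^{-s}H(\sqrt\alpha).
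\end{equation}
All sums converge absolutely for $\sigma>3$ by Weil's bound.

\subsection{The diagonal term}
There is $\theta<1/2$ with $|\alpha_j(p)|\leq p^\theta$ for all $p$ and $j$ \cite{LRS,JS1}. Littlewood's identity gives
$$\sum_{\nu\geq0}A(1,p^\nu)x^\nu=\Big(1-x^2\prod_j\alpha_j(p)\Big)\prod_{i<j}\big(1-\alpha_i(p)\alpha_j(p)x\big)^{-1}.$$
Hence $D_\ell(s,\Pi)=\eta_\ell(s)D_1(s,\Pi)$, where $\eta_\ell$ is multiplicative in $\ell$, rational in the $p^{-s}$ and holomorphic near $\sigma\geq1/2$, and
\begin{equation}\label{eta}
\eta_\ell(s),\ \eta_\ell'(s)\ll\ell^{\theta-1/2+\varepsilon}\qquad(\sigma=1/2).
\end{equation}
By Kim \cite{Ki}, $\wedge^2\Pi$ agrees at all unramified places with an isobaric sum of unitary cuspidal representations. Thus $D_\ell$ is meromorphic, and
\begin{equation}\label{kim}
|\alpha_i(p)\alpha_j(p)|\leq p^{1/2}\qquad(i\neq j,\ p\nmid N).
\end{equation}
For cuspidal $\Pi$, the only possible pole of $D_1$ in $\sigma\geq1/2$ is a simple pole at $s=1/2$, it occurs only if $\omega=1$, and $D_1$ does not vanish at $s=1/2$ \cite{JS2,Sh}.

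\section{The Shalika coefficient}\label{shalika}

\subsection{Unfolding}
We realize $\Pi$ in the space of smooth automorphic forms. If $\Pi=\boxplus\,\Pi_i$ is not cuspidal, we use Eisenstein series multiplied by $\prod_{i<j}L(1+z_i-z_j,\Pi_i\times\widetilde\Pi_j)$, evaluated at $z=0$. The poles of this product are cancelled by zeros of the Eisenstein series, and the Whittaker coefficient is not identically zero.

For $\varphi\in\Pi$ and $\alpha,\beta\in\Q$, let $W^{\alpha,\beta}$ be the Fourier coefficient of $\varphi$ along the upper triangular unipotent group with respect to $\psi(\alpha x_{12}+\beta x_{23}+x_{34})$. The Whittaker function is $W_\varphi=W^{1,1}$, and $W^{\alpha,1}(\g)=W_\varphi(\diag(\alpha,1,1,1)\g)$ for $\alpha\neq0$.

Let $\jmath(g_1,g_2)\in\GL_4$ act by $g_1$ on the coordinates $1,3$ and by $g_2$ on the coordinates $2,4$. It normalizes the abelian group $U=\langle12,14,32,34\rangle$, and acts on the matrix $\mathsf{X}=\left(\begin{smallmatrix}x_{12}&x_{14}\\x_{32}&x_{34}\end{smallmatrix}\right)$ of coordinates by $\mathsf{X}\mapsto g_1\mathsf{X}g_2^{-1}$. Put $\iota(g)=\jmath(g,g)$, so that $\iota(a(y))=\diag(y,y,1,1)$ and $\iota(n(t))=u_{13}(t)u_{24}(t)$. We define
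$$\Psi_\varphi(\g)=\int_{[U]}\varphi(u\g)\psi(-x_{12}-x_{34})\,du,\qquad\Phi(g)=\Phi_\varphi(g)=\Psi_\varphi(\iota(g)).$$
Conjugation preserves the trace of $\mathsf{X}$, so $\Phi$ is a function on $\GL_2(\Q)\backslash\GL_2(\A)$ with central character $\omega$. Let $W_\Phi(g)=\int_{\Q\backslash\A}\Phi(n(t)g)\psi(-t)\,dt$, and let $\mathsf{w}$ be the permutation matrix of the transposition $(12)$.

\begin{lemma}\label{unfold}
As iterated sums and integrals we have
\begin{align}
\int_{\Q\backslash\A}\Phi(n(t)g)\,dt&=\int_\A\sum_{\beta\in\Q}W^{1,\beta}(u_{32}(x)\iota(g))\,dx,\label{const}\\
W_\Phi(g)&=\int_\A\int_\A\sum_{\alpha\in\Q}W^{\alpha,1}(\mathsf{w}u_{12}(t)u_{32}(x)\iota(g))\psi(-t)\,dt\,dx.\label{whit}
\end{align}
\end{lemma}

\textbf{Proof.} Let $\varphi_C$ be the Fourier coefficient of $\varphi$ along $C=\langle12,14,34\rangle$ with respect to $\psi(x_{12}+x_{34})$. Both $u_{24}$ and $u_{32}$ normalize $C$ and fix this character, and
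\begin{equation}\label{comm}
u_{24}(r)u_{32}(x)=u_{32}(x)u_{34}(-rx)u_{24}(r).
\end{equation}
Put $P(\g)=\int_{\Q\backslash\A}\varphi_C(u_{24}(r)\g)\,dr$. By \eqref{comm}, $P(u_{32}(\xi)\g)$ is the $\xi$-th Fourier coefficient of $r\mapsto\varphi_C(u_{24}(r)\g)$ for $\xi\in\Q$. Hence $\varphi_C(\g)=\sum_\xi P(u_{32}(\xi)\g)$, with absolute and locally uniform convergence. Integrating over $[\langle32\rangle]$, we get $\Psi_\varphi(\g)=\int_\A P(u_{32}(x)\g)\,dx$.

The commutator of $u_{32}(x)$ and $\iota(n(t))$ is an element of $C$ of trace zero, and $P$ is left invariant under $u_{24}(\A)$. Therefore
$$\Phi(n(t)g)=\int_\A P(u_{13}(t)u_{32}(x)\iota(g))\,dx.$$
It remains to compute $P_\eta(\g)=\int_{\Q\backslash\A}P(u_{13}(t)\g)\psi(-\eta t)\,dt$ for $\eta=0,1$. Fourier expansion along $u_{23}$ gives $P_0=\sum_\beta W^{1,\beta}$, which proves \eqref{const}.

For $\eta=1$, let $\varphi_{C'}$ be the Fourier coefficient along $C'=\langle13,14,24,34\rangle$ with respect to $\psi(x_{13}+x_{34})$, and put $Q(\g)=\int_{\Q\backslash\A}\varphi_{C'}(u_{23}(r)\g)\,dr$. Both $u_{12}$ and $u_{23}$ normalize $C'$ and fix its character, and their commutator is $u_{13}$. As before we obtain $\varphi_{C'}(\g)=\sum_\xi Q(u_{12}(\xi)\g)$, so
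$$P_1(\g)=\int_{\Q\backslash\A}\varphi_{C'}(u_{12}(t)\g)\psi(-t)\,dt=\int_\A Q(u_{12}(t)\g)\psi(-t)\,dt.$$
Conjugation by $\mathsf{w}$ preserves $\langle13,14,23,24,34\rangle$ and turns $x_{13}+x_{34}$ into $x_{23}+x_{34}$. Fourier expansion along $u_{12}$ now gives $Q(\g)=\sum_\alpha W^{\alpha,1}(\mathsf{w}\g)$, and \eqref{whit} follows.\\

We identify $\Pi_\infty$ with its Whittaker model. Since $\Pi_\infty$ is unitary and generic, a vector is determined by its restriction to $\GL_3(\R)$ \cite[Section 3]{JS1}. By \cite[Proposition 5]{Ja}, these restrictions include the space $\mathcal{K}$ of all smooth functions that transform by $\psi$ under the upper triangular unipotent group and have compact support modulo this group.

\begin{lemma}\label{degenerate}
If $\varphi$ is a pure tensor with archimedean component in $\mathcal{K}$, then $W^{0,1}$ vanishes on $\GL_3(\A)$.
\end{lemma}

\textbf{Proof.} For cuspidal $\Pi$ this is clear. In general, $\mathcal{K}$ is stable under $\GL_3(\R)$, so it suffices to show that the functional $\lambda(W)=W^{0,1}(1)$ vanishes on $\mathcal{K}$ for every choice of the finite component. The element $E_{i4}$ of the Lie algebra multiplies $W(g)$ by $2\pi\sqrt{-1}\,g_{3i}$. By equivariance, $\lambda$ annihilates $(g_{3i}-\delta_{3,i})W$ for $i=1,2,3$. By Hadamard's lemma, $\lambda(W)$ then depends only on the restriction of $W$ to $\GL_2(\R)$. Repeating the argument with $E_{13}$ and $E_{23}$, we find that it depends only on the restriction to $\GL_1(\R)$. On $C_c^\infty(\R^\times)$ the element $E_{12}$ acts invertibly, while $\lambda\circ E_{12}=0$. Hence $\lambda=0$.

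\subsection{The finite places}
Let $W_\fin$ be the finite Whittaker newvector, which is fixed by $K_1(N)$, with $W_\fin(1)=1$. By Shintani's formula and its extension to ramified primes \cite{Mi}, for $n,d\in\Q^\times$ we have
\begin{equation}\label{shintani}
W_\fin(\diag(nd,d,1,1))=A(|n|,|d|)\,|n|^{-3/2}d^{-2}
\end{equation}
if $n,d\in\Z$, and the left hand side vanishes otherwise. For $W\in\mathcal{K}$ and $y>0$ put
\begin{equation}\label{defV}
V_{W,y}(\alpha)=|\alpha|^{-3/2}\int_{\R^2}W\begin{pmatrix}0&-\alpha y&0\\y&ty&0\\0&xy&1\end{pmatrix}e(-t)\,dt\,dx.
\end{equation}
The integrand is compactly supported in $(\alpha,t,x)\in\R^\times\times\R^2$. This is seen from the determinant, the last row, and the minors of the last two rows.

\begin{lemma}\label{kloosterman}
Let $W\in\mathcal{K}$ and $\varphi=W\otimes\Pi(\jmath(1,a(1/\ell)_\fin))W_\fin$. Then $\Phi_\varphi$ is right invariant under $K_1(\ell N)$. If $V_{W,y}$ is supported in $\alpha>0$, then for $m\in\N$ we have
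$$\mathcal{S}_\ell(m;V_{W,y})=m\,\ell^{1/2}\,W_\Phi(a(m)_\fin a(y)_\infty).$$
\end{lemma}

\textbf{Proof.} For $g\in K_1(\ell N)$ we have $\jmath(g,a(\ell)ga(1/\ell))\in K_1(N)$, which gives the invariance. In \eqref{whit} we drop $\alpha=0$ by Lemma \ref{degenerate} and replace $\alpha$ by $-\alpha$. The archimedean integral is $|\alpha|^{3/2}V_{W,y}(\alpha)$, so we may assume that $\alpha>0$. The finite integral is
\begin{align*}
I&=\iint_{\A_\fin^2}W_\fin\big(\diag(-\alpha,1,1,1)\mathsf{w}u_{12}(t)u_{32}(x)\diag(m,m/\ell,1,1)\big)\psi_\fin(-t)\,dt\,dx\\
&=\frac{m}{\ell^2}\iint_{\A_\fin^2}W_\fin\big(\diag(-\alpha m/\ell,m,1,1)u_{21}(t)u_{31}(x)\big)\psi_\fin(-\ell t)\,dt\,dx.
\end{align*}
Here we have substituted $t\mapsto\ell t$ and $x\mapsto\ell x/m$, and used the right invariance under $\mathsf{w}$. Right translation by $u_{14}(b)$, $b\in\widehat\Z$, multiplies the integrand by $\psi_\fin(xb)$. Hence $x$ is restricted to $\widehat\Z$, and $u_{31}(x)$ can be dropped.

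The $t$-integral is a sum over the reduced fractions $r/c\in\Q/\Z$. We have $u_{21}(r/c)\in\left(\begin{smallmatrix}c&\bar r\\0&1/c\end{smallmatrix}\right){\rm SL}_2(\Z)$ with $r\bar r\equiv1\pmod c$, and
$$\begin{pmatrix}-\alpha m/\ell&\\&m\end{pmatrix}\begin{pmatrix}c&\bar r\\&1/c\end{pmatrix}=\begin{pmatrix}1&-n\bar r/c\\&1\end{pmatrix}\begin{pmatrix}-nd&\\&d\end{pmatrix},\qquad d=\frac mc,\quad n=\frac{\alpha c^2}{\ell}.$$
Since $\psi_\fin(\xi)=e(-\xi)$ for $\xi\in\Q$, the sum over $r$ is $S(n,\ell,c)$. By \eqref{shintani},
$$I=\frac{m}{\ell^2}\sum_{\substack{dc=m\\n=\alpha c^2/\ell\in\N}}\frac{A(n,d)S(n,\ell,c)}{n^{3/2}d^2}=\frac{1}{m\ell^{1/2}\alpha^{3/2}}\sum_{\substack{dc=m\\n=\alpha c^2/\ell\in\N}}\frac{A(n,d)S(n,\ell,c)}{c}.$$
All variables are confined to compact sets, so the interchanges are justified. Summing over $\alpha$ completes the proof.

\section{Test vectors}\label{vectors}

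Let $X_0\geq4$ be a large absolute constant. A \emph{test function of scale $X$} is a function of the form
$$V(\alpha)=\begin{cases}v(\alpha/X),&X\leq X_0,\\e(\pm2\sqrt\alpha)\,v(\alpha/X),&X>X_0,\end{cases}$$
where $v$ is smooth and supported in $[1/2,2]$. We write $\|v\|$ for the $C^J$-norm of $v$, where $J$ is sufficiently large in terms of the fixed parameters of the estimate at hand.

\begin{lemma}\label{test}
For each test function $V$ of scale $X$ there is $W_0\in\mathcal{K}$, depending linearly on $v$, such that $V=V_{W,y}$ with
$$(W,y)=\begin{cases}\big(X^{-1/2}\,\Pi(\jmath(1,a(1/X)))W_0,\ 1\big),&X\leq X_0,\\\big(X^{3/4}W_0,\ X^{-1/2}\big),&X>X_0.\end{cases}$$
Every continuous seminorm of $W_0\in\Pi_\infty$ is $O(\|v\|)$, uniformly in $X$.
\end{lemma}

\textbf{Proof.} A smooth compactly supported function $G$ on the lower triangular subgroup of $\GL_3(\R)$ extends by $\psi$-equivariance, and by zero outside the open cell, to an element $W_G\in\mathcal{K}$. For $G$ supported in a fixed compact set, the map $G\mapsto W_G\in\Pi_\infty$ is continuous by the closed graph theorem. Fix $\phi\in C_c^\infty(\R)$ with integral $1$.

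Let $X\leq X_0$. We take $W_0=\Pi(\mathsf{w})W_G$, where $G(g)$ is
$$|g_{11}|^{3/2}v(-g_{11})\,\phi(g_{21})e(Xg_{21})\,\phi(g_{31})$$
times a fixed bump function that equals $1$ at $g_{22}=g_{33}=1$, $g_{32}=0$. Multiplying the matrix in \eqref{defV}, with $y=1$, by $\diag(1,1/X,1)\mathsf{w}$ gives the lower triangular matrix with first column $(-\alpha,t,x)/X$ whose other columns are those of the identity. Hence
$$V_{W,1}(\alpha)=|\alpha|^{-3/2}X^{-1/2}\cdot|\alpha/X|^{3/2}v(\alpha/X)\cdot X^2=V(\alpha).$$

Let $X>X_0$ and $y=X^{-1/2}$. For $t\neq0$ the matrix in \eqref{defV} equals
$$u_{12}(-\alpha/t)\begin{pmatrix}\alpha y/t&0&0\\y&ty&0\\0&xy&1\end{pmatrix}.$$
Fix a smooth function $\phi_1$ that is supported in $[1/4,4]$ and equals $1$ on $[1/2,2]$. We take $W_0=W_G$, where $G(g)$ is $v_1(g_{11}g_{22})\phi_1(\mp g_{22})\phi(g_{32})$ times a fixed bump function that equals $1$ for $|g_{21}|\leq1$, $g_{31}=0$, $g_{33}=1$. Here $v_1$ is supported in $[1/2,2]$. With $\beta=\alpha/X$ we obtain
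$$V_{W,y}(\alpha)=\frac{v_1(\beta)}{\beta^{3/2}}\,y^{-1/2}\int_\R\phi_1(\mp\tau)e\Big(-\frac{\tau+\beta/\tau}{y}\Big)d\tau=\frac{v_1(\beta)}{\beta^{3/2}}\,e(\pm2\sqrt\alpha)I_y(\beta),$$
say. The only stationary point is $\tau=\mp\sqrt\beta$, and it is non-degenerate. If $X_0$ is large enough, stationary phase shows that $|I_y(\beta)|\asymp1$ and $I_y^{(j)}(\beta)\ll_j1$ on $[1/2,2]$. We choose $v_1(\beta)=\beta^{3/2}v(\beta)/I_y(\beta)$. In both cases all derivatives of $G$ are $O(\|v\|)$, and the lemma follows.

\section{A summation formula}\label{sum}

In this section $\Pi$ is cuspidal. Its vectors are then bounded functions, and $\|\varphi\|_\infty$ is a continuous seminorm. We write $\|\Phi\|$ for the $L^2$-norm on $\GL_2(\Q)\A^\times\backslash\GL_2(\A)$.

\begin{lemma}\label{meanvalue}
There is a continuous seminorm $\mathfrak{n}$ on $\Pi_\infty$ with the following property. Let $W_0\in\Pi_\infty$ and $0<X\leq X_0$. Put $b_\ell=a(1/\ell)_\fin a(1/X)_\infty$ and $\varphi_\ell=\Pi(\jmath(1,b_\ell))(W_0\otimes W_\fin)$. Then for all $L\geq1$ we have
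$$\sum_{L\leq\ell<2L}\ell\,\|\Phi_{\varphi_\ell}\|^2\leq X\,\mathfrak{n}(W_0)^2.$$
\end{lemma}

\textbf{Proof.} For $\varphi\in\Pi$ and $b\in\GL_2(\A)$ put
$$Q_\varphi(b)=\|\Phi_{\Pi(\jmath(1,b))\varphi}\|^2=\int|\Psi_\varphi(\jmath(g,gb))|^2\,dg.$$
For $\gamma\in\GL_2(\Q)$, the number $\Psi_\varphi(\jmath(1,\gamma)\g)$ is the Fourier coefficient of $u\mapsto\varphi(u\g)$ on $[U]$ with respect to $\psi({\rm tr}\,\mathsf{X}\gamma^{-1})$. By Bessel's inequality,
$$\sum_{\gamma\in\GL_2(\Q)}|\Psi_\varphi(\jmath(g,\gamma g_2))|^2\leq\|\varphi\|_\infty^2.$$
Let $Y>0$. We integrate this over the set of $g_2\in\GL_2(\Q)\backslash\GL_2(\A)$ with $|\det g^{-1}g_2|\asymp Y$, which has bounded volume. Unfolding and integrating over $g$, we get
\begin{equation}\label{rankin}
\int_{|\det b|\asymp Y}Q_\varphi(b)\,db\ll\|\varphi\|_\infty^2.
\end{equation}

Now let $\varphi=W_0\otimes W_\fin$. Fix a compact neighbourhood $\Omega$ of the identity in $\GL_2(\R)$, and put $\Omega_1=\GL_2(\widehat\Z)\times\Omega$ and $\Omega_2=K_1(N)\times\Omega$. A change of variables in $g$ shows that $Q_\varphi(k_1bk_2)=Q_{\Pi(\jmath(k_1^{-1},k_2))\varphi}(b)$, and the finite parts of $k_i\in\Omega_i$ fix $\varphi$. Sobolev's inequality on $\Omega\times\Omega$ therefore gives
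$$Q_\varphi(b_\ell)\ll\sum_D\int_{\Omega_1}\int_{\Omega_2}Q_{D\varphi}(k_1b_\ell k_2)\,dk_2\,dk_1,$$
where $D$ runs over a fixed finite set of differential operators. The image of $dk_1\,dk_2$ under $(k_1,k_2)\mapsto k_1b_\ell k_2$ has density at most
$${\rm vol}\big(\Omega_1^{-1}\Omega_1\cap b_\ell\Omega_2\Omega_2^{-1}b_\ell^{-1}\big)\ll X/\ell.$$
Indeed, in this intersection one off-diagonal entry is divisible by $\ell$ and one is $O(X)$ at infinity. The sets $\Omega_1b_\ell\Omega_2$ are disjoint for different $\ell$, and for $L\leq\ell<2L$ they lie in the region $|\det b|\asymp L/X$. The lemma now follows from \eqref{rankin}.

\begin{prop}\label{summation}
Let $V$ be a test function of scale $X$. There are coefficients $\mathcal{C}_\ell(\pi,d;V)$, linear in $v$, such that for all $\ell,m\in\N$ we have
\begin{equation}\label{sumformula}
\mathcal{S}_\ell(m;V)=m^{1/2}\int_{(\ell N,\omega)}\sum_{d\mid\ell N}\mathcal{C}_\ell(\pi,d;V)\lambda_\pi(m/d)\,d\pi.
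\end{equation}
For every fixed $C\geq0$ and all $L\geq1$ they satisfy
\begin{multline}\label{Cbound}
\sum_{\ell\leq L}\int_{(\ell N,\omega)}\sum_{d\mid\ell N}\frac{|\mathcal{C}_\ell(\pi,d;V)|^2}{d}\big(1+T_\pi\min(1,X^{1/2})\big)^C\,d\pi\\
\ll\|v\|^2\big(L(X+X^{-1})\big)^\varepsilon(1+X)^{1+\vartheta}.
\end{multline}
\end{prop}

\textbf{Proof.} Take $(W,y)$ from Lemma \ref{test} and $\Phi$ from Lemma \ref{kloosterman}. All derivatives of $\Phi$ are square-integrable. The spectral theorem \cite[Section 2.2]{MV} gives $W_\Phi=\int_{(\ell N,\omega)}W_{\Phi_\pi}\,d\pi$ and $\int\|\Phi_\pi\|^2d\pi\leq\|\Phi\|^2$, since one-dimensional representations do not contribute to $W_\Phi$. By newform theory,
$$W_{\Phi_\pi}(a(m)_\fin a(y)_\infty)=m^{-1/2}\sum_{d\mid\ell N}\lambda_\pi(m/d)\kappa_{\pi,d}(y)$$
with functions $\kappa_{\pi,d}$ in the Kirillov model of $\pi_\infty$. We define
\begin{equation}\label{defC}
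\mathcal{C}_\ell(\pi,d;V)=\ell^{1/2}\kappa_{\pi,d}(y).
\end{equation}
This is a linear combination of the Shalika periods $\langle\Phi,\phi\rangle$, $\phi\in\pi$, and \eqref{sumformula} follows from Lemma \ref{kloosterman}.

We use the Rankin--Selberg formula for the norm \cite[Section 2.2]{MV} together with the lower bounds for $L(1,{\rm Ad}\,\pi)$ \cite{HL} and for Dirichlet $L$-functions on the $1$-line. They give
$$\sum_{m\mid(\ell N)^\infty}\int_{\R^\times}|W_{\Phi_\pi}(a(m)_\fin a(y)_\infty)|^2\frac{dy}{|y|}\ll(\ell T_\pi)^\varepsilon\|\Phi_\pi\|^2.$$
The Dirichlet inverse $\mu_\pi$ of $\lambda_\pi$ satisfies $\sum_{m\mid(\ell N)^\infty}|\mu_\pi(m)|m^{-1/2}\ll\ell^\varepsilon$. By Young's inequality we conclude that
\begin{equation}\label{kirnorm}
\sum_{d\mid\ell N}\frac1d\int_{\R^\times}|\kappa_{\pi,d}(y)|^2\frac{dy}{|y|}\ll(\ell T_\pi)^\varepsilon\|\Phi_\pi\|^2.
\end{equation}
The same holds after applying any element of the enveloping algebra of $\mathfrak{gl}_2$ to both sides.

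Let $X\leq X_0$, so that $y=1$. Let $\Delta$ be the Casimir element, and let $\partial=\diag(1,0)\in\mathfrak{gl}_2$, which acts by $y\,d/dy$ in the Kirillov model. By \eqref{kirnorm} and the one-dimensional Sobolev inequality,
$$\sum_d\frac{|\kappa_{\pi,d}(1)|^2}{d}\ll(\ell T_\pi)^\varepsilon\big(\|\Phi_\pi\|^2+\|\partial\Phi_\pi\|^2\big).$$
Conjugation by $\jmath(1,a(1/X))^{-1}$ fixes $\iota(\partial)$. It maps the raising operator $E_{13}+E_{24}$ to $E_{13}+XE_{24}$ and the lowering operator $E_{31}+E_{42}$ to $E_{31}+X^{-1}E_{42}$. It thus maps $\iota(X\Delta)$ to an operator with bounded coefficients. Lemma \ref{meanvalue} therefore applies to $(X\Delta)^j\partial^i\Phi$ for fixed $i,j$. Its factor $X$ cancels the square of the factor $X^{-1/2}$ in Lemma \ref{test}, and we get
$$\sum_{\ell\leq L}\ell\,\|(X\Delta)^j\partial^i\Phi\|^2\ll L^\varepsilon\|v\|^2.$$
This implies \eqref{Cbound}.

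Let $X>X_0$. Every $\kappa$ in the Kirillov model of $\pi_\infty$ satisfies $\kappa(y)\ll y^{1/2-\vartheta-\varepsilon}$ times a Sobolev norm of fixed order, uniformly in $\pi$ \cite[Proposition 3.2.3]{MV}. We combine this with \eqref{kirnorm} and apply Lemma \ref{meanvalue}, with $1$ in place of $X$, to the derivatives of $\Phi$. The left hand side of \eqref{Cbound} is then $\ll L^\varepsilon\|v\|^2X^{3/2}y^{1-2\vartheta-\varepsilon}$. Since $y=X^{-1/2}$, the proof is complete.\\

Weyl's law gives $\int_{T_\pi\leq T}d\pi\ll_\ell T^2$. By the Cauchy--Schwarz inequality we deduce that
\begin{equation}\label{pointwise}
\mathcal{S}_\ell(m;V)\ll_\ell\|v\|\,m^{1/2+\vartheta+\varepsilon}(X+X^{-1})^{1/2+\varepsilon}(1+X)^{\vartheta/2}.
\end{equation}
This proves \eqref{sqrt}, because for $m=p$ the term $d=p$ in \eqref{defS} is $O(p^{1/2})$ by \eqref{kim}.

\section{Proof of Theorem \ref{thm1}}\label{proof1}

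\subsection{The cuspidal case}\label{cuspcase}
By \eqref{adm} and a smooth dyadic partition of unity, we can write $V_s$ as a sum of test functions $V$, with at most two for each scale $X\in2^\Z$. They are holomorphic in $s$ and satisfy
\begin{equation}\label{sizes}
\|v\|\ll X^{B/2-\sigma}\quad(X\leq X_0),\qquad\|v\|\ll X^{-1/4-\sigma}\quad(X>X_0).
\end{equation}
Let $\Pi$ be cuspidal and $B=3$. The sum $\mathcal{S}_\ell(m;V)$ is empty unless $m^2\geq1/(2X)$. For $\sigma>3/4+\vartheta/2$ we therefore obtain from \eqref{pointwise} that
$$\sum_m\frac{|\mathcal{S}_\ell(m;V)|}{m^{2\sigma}}\ll_\ell\begin{cases}X^{1/4-\vartheta/2-\varepsilon},&X\leq X_0,\\X^{1/4+\vartheta/2-\sigma+\varepsilon},&X>X_0.\end{cases}$$
This is summable over $X$. Hence \eqref{geom}, with $V_s$ decomposed in this way, continues to $\sigma>3/4+\vartheta/2$.

We define
\begin{equation}\label{defP}
\mathcal{P}_\ell(\pi;s,\hh)=\ell^s\sum_V\sum_{d\mid\ell N}\frac{\mathcal{C}_\ell(\pi,d;V)}{d^{s'}}.
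\end{equation}
By \eqref{Cbound}, \eqref{sizes} and Minkowski's inequality, for $T\geq1$ and $1/2\leq\sigma<1$ we have
\begin{equation}\label{Pbound}
\Big(\sum_{\ell\leq L}\int_{T\leq T_\pi<2T}|\mathcal{P}_\ell(\pi;s,\hh)|^2d\pi\Big)^{1/2}\ll L^{\sigma+\varepsilon}T^{2\sigma-3+\varepsilon}.
\end{equation}
The dominant scale is $X\asymp T^{-2}$. For fixed $\ell$, the same bound in $T$ holds in the larger strip $1/4+\vartheta/2<\sigma<1$, and the series \eqref{defP} is holomorphic there as an $L^2$-valued function.

Since $(q,\ell N)=1$, the Hecke relations give
$$\sum_{q\mid m}\frac{\lambda_\pi(m/d)}{m^{s'}}=\frac{L(s',\pi)\Lambda_\pi(q;s')}{(dq)^{s'}}\qquad(d\mid\ell N).$$
For $3/4+\vartheta/2<\sigma<1$, inserting \eqref{sumformula} into \eqref{geom} produces an absolutely convergent expression, and we obtain
\begin{equation}\label{right}
\mathcal{M}_{q,\ell}(s;\hh)=\mathscr{N}\hh\cdot D_\ell(s,\Pi)+\mathcal{M}^\vee_{\ell,q}(s;\hh).
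\end{equation}
By \eqref{Pbound}, Weyl's law and the convexity bound, \eqref{dual} converges absolutely and is holomorphic in each of the strips $1/4+\vartheta/2<\sigma<3/4$ and $3/4<\sigma<1$. In particular \eqref{right} holds throughout the second strip.

On the line $\sigma=3/4$ the integrand has poles. They come from the Eisenstein series for which $L(s',\pi)$ has a factor $\zeta(s'\pm it)$. On such a polar divisor the Satake parameters of $\pi$ at $p\mid q$ are $p^{s'-1}$ and $\omega(p)p^{1-s'}$, so that $\Lambda_\pi(q;s')q^{-s'}=e_q(s)$. Hence $L(s',\pi)(\Lambda_\pi(q;s')q^{-s'}-e_q(s))$ is holomorphic in $s$ and $t$, and $\mathcal{M}^\vee_{\ell,q}-e_q\mathcal{M}^\vee_{\ell,1}$ is holomorphic across the line.

By \eqref{right} with $q=1$, the function $\mathcal{M}^\vee_{\ell,1}$ continues meromorphically from the second strip to the first. We define the polar term $\mathcal{R}_\ell(s;\hh)$ as the difference between this continuation and the integral \eqref{dual} with $q=1$. The continuation of $\mathcal{M}^\vee_{\ell,q}$ is then $\mathcal{M}^\vee_{\ell,q}+e_q\mathcal{R}_\ell$, which proves \eqref{formula} with the main term \eqref{main}.

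For $1/2\leq\Re s'<1$ we have the standard bound
$$\int_{(\ell N,\omega),\ T_\pi\leq T}|L(s',\pi)|^2\,d\pi\ll(\ell T^2)^{1+\varepsilon}.$$
It follows from the approximate functional equation and the spectral large sieve \cite{DI,Dr}, and from the convexity bound for the Eisenstein series. Moreover $\Lambda_\pi(q;s')\ll q^{\vartheta+\varepsilon}$. By the Cauchy--Schwarz inequality and \eqref{Pbound}, the square root of the left hand side of \eqref{dualbound} is
$$\ll q^{1/2-2\sigma+\vartheta+\varepsilon}L^{\sigma+1/2+\varepsilon}\sum_{T\in2^{\N_0}}T^{2\sigma-2+\varepsilon}.$$
This proves \eqref{dualbound}.

\subsection{The polar term}\label{polar}
We keep $\Pi$ cuspidal. Let $q\nmid\ell N$ be prime and $\sigma=1/2$. Then
\begin{equation}\label{eq}
e_q(s)=\omega(q)q^{2-4s}+q^{-1}\big(1-\omega(q)q^{2-4s}\big).
\end{equation}
For $s\neq1/2$, formula \eqref{formula} shows that $\mathcal{R}_\ell$ is the limit of $(\mathcal{M}_{q,\ell}-\mathscr{N}\hh\cdot D_\ell)/e_q$ as $q\to\infty$. Thus it is linear in $\hh$ and independent of the choices made above.

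Let $k\geq4$, and write $\mathcal{M}^*_{q,\ell}(s,\Pi)$ for the left hand side in Theorem \ref{thm2}. We claim that
\begin{equation}\label{old}
\mathcal{M}_{q,\ell}(s;\hh_k)=\mathcal{M}^*_{q,\ell}(s,\Pi)+O(\ell^\varepsilon q^{-1/2}).
\end{equation}
By Deligne's bound it suffices to show that $w_q(s,f)\ll q^{-1/2}$ for $f$ of level $1$. Consider the $q$-part of \eqref{defM}. For $q\nmid d$ we are at level $q$, where $f$ contributes two orthonormal forms. Up to bounded factors, their coefficients are $q^{-1/2}\lambda_f(n)$ and $\lambda_f(n/q)-\lambda_f(q)\lambda_f(n)/(q+1)$, see \cite[Section 2]{ILS}. Since $q\nmid\ell$ and $\theta<1/2$, they contribute $O(1/q)$. For $q\mid d$ we use \eqref{kim}, which gives $A(q^a,q^b)\ll(1+a+b)^{O(1)}q^{a\theta+b/2}$. These terms contribute $O(q^{-1/2})$, and \eqref{old} follows.

Fix $\ell$ and $s\neq1/2$ with $\sigma=1/2$, and let $q\to\infty$ through the primes $q\equiv1\pmod N$. We apply \eqref{formula} and \eqref{old} to $(s,\Pi)$ and to $(1-s,\widetilde\Pi)$, and compare the results by \eqref{FE}. Writing $\widetilde{\mathcal{R}}_\ell$ for the polar term of $\widetilde\Pi$, we get
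$$D_\ell(s,\Pi)+q^{2-4s}\mathcal{R}_\ell(s;\hh_k)=\gamma_k(s)q^{2-4s}D_\ell(1-s,\widetilde\Pi)+\gamma_k(s)\widetilde{\mathcal{R}}_\ell(1-s;\hh_k)+o(1).$$
By the prime number theorem in progressions, $q^{2-4s}$ has more than one limit point. Hence $\mathcal{R}_\ell(s;\hh_k)=\gamma_k(s)D_\ell(1-s,\widetilde\Pi)$, and this extends to all $s$ by analytic continuation.

\subsection{The non-cuspidal case}
Sections \ref{kuz}--\ref{vectors} apply to every $\Pi$, but now $\Phi$ need not be square-integrable. We fix $\ell$ and determine the growth of $\Phi$. Let $y\geq1$ be real and $\mathsf{k}\in{\rm O}(2)\GL_2(\widehat\Z)$. Since $\Phi$ has uniform moderate growth, $\Phi(n(t)a(y)\mathsf{k})$ differs from its constant term by a rapidly decreasing function of $y$. By \eqref{const} and a change of variables, the constant term is
$$y^{-1}\int_\A\sum_{\beta\in\Q}W^{1,\beta}\big(\iota(a(y))u_{32}(x)\iota(\mathsf{k})\big)\,dx.$$
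By \eqref{comm}, inserting $u_{24}(b)$ to the right of $u_{32}(x)$ multiplies each term by $\psi(xb)$. So the finite part of $x$ lies in a compact set, and we can save any power of $x_\infty$, uniformly in $y$, at the cost of differentiating $\varphi$. Integration by parts along $u_{23}$ then shows that the terms $\beta\neq0$ are rapidly decreasing in $y$.

The function $W^{1,0}$ depends only on the constant term of $\varphi$ along the parabolic subgroup of type $(2,2)$. The element $\iota(a(y))$ is central in its Levi subgroup, the square root of the modulus character at this element is $y^2$, and the exponents of $\Pi$ are unitary. Consequently
$$\Phi(n(t)a(y)\mathsf{k})=\sum_\nu y^{1+i\tau_\nu}(\log y)^{j_\nu}f_\nu(\mathsf{k})+O(y^{-1})$$
for a finite set of pairs $(\tau_\nu,j_\nu)\in\R\times\N_0$ depending only on $\Pi$. The smooth functions $f_\nu$ and the implied constant are controlled by continuous seminorms of $\varphi$ whose order does not depend on $\ell$, and the same holds for the derivatives of $\Phi$.

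Following Zagier \cite{Zag} (see also \cite[Section 4.3]{MV}), we subtract a finite sum of Laurent coefficients of Eisenstein series with the same leading terms. The difference and its derivatives are $O(y^\varepsilon)$, so they are square-integrable. We define $\mathcal{C}_\ell$ by \eqref{defC} for this difference. Then \eqref{sumformula} holds with an additional finite sum $m^{1/2}\sum_\nu\beta_\nu(V)\lambda^{(\nu)}(m)$ on the right. Each $\lambda^{(\nu)}(m)$ is a derivative in $z$, at a point with $\Re z=1/2$, of
$$\sum_{ab=m/d}\chi_1(a)\chi_2(b)(a/b)^z$$
for fixed $d\mid\ell N$ and fixed Dirichlet characters $\chi_1,\chi_2$.

For $X>X_0$ the proof of \eqref{Cbound} is unchanged for fixed $\ell$. The archimedean Whittaker functions of the subtracted Eisenstein series are $O(y^{-\varepsilon})$ as $y\to0$, so $\beta_\nu(V)\ll_\ell\|v\|X^{3/4+\varepsilon}$. For $X\leq X_0$, the moderate growth of $\Pi_\infty$ gives
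$$\sum_\nu|\beta_\nu(V)|^2+\int_{(\ell N,\omega)}\sum_d|\mathcal{C}_\ell(\pi,d;V)|^2\,T_\pi^{10}\,d\pi\ll_\ell\|v\|^2X^{-B_0},$$
where $B_0$ depends only on $\Pi$. Let $B\geq B_0+10$. By \eqref{sizes}, the series \eqref{defP} and the integral \eqref{dual} converge absolutely for $1/4+\vartheta/2<\sigma<4$, $\sigma\neq3/4$. The bound for $\mathcal{M}^\vee_{\ell,q}$ in Theorem \ref{thm1} follows. For $3<\sigma<4$ we obtain \eqref{right} with the additional term
$$\mathcal{E}_{q,\ell}(s)=\ell^s\sum_\nu\Big(\sum_V\beta_\nu(V)\Big)\sum_{q\mid m}\frac{\lambda^{(\nu)}(m)}{m^{s'}}$$
on the right. The sum over $V$ converges for $1/2<\sigma<4$, and the sum over $m$ is a combination of Dirichlet $L$-functions and their derivatives. Hence $\mathcal{E}_{q,\ell}$ is meromorphic in this strip.

As in \cite[Section 10]{BK}, the continuation of \eqref{moment} to $1/2\leq\sigma<1$ equals \eqref{moment} plus the sum $\mathcal{R}^{\rm Eis}_{q,\ell}(s)$ of the residues of its Eisenstein integrand at the poles of $L(s\pm it,\Pi)$. The line $\sigma=3/4$ is crossed exactly as in Section \ref{cuspcase}. This proves \eqref{formula} for $1/2<\sigma<3/4$ with
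\begin{equation}\label{general-main}
\mathcal{N}_{q,\ell}(s;\hh)=\mathscr{N}\hh\cdot D_\ell(s,\Pi)+e_q(s)\mathcal{R}_\ell(s;\hh)+\mathcal{E}_{q,\ell}(s)-\mathcal{R}^{\rm Eis}_{q,\ell}(s).
\end{equation}
The last two terms are absent for cuspidal $\Pi$. Both moments in \eqref{formula} are holomorphic near $\sigma=1/2$, so \eqref{general-main} and the identity extend to this line. The proof of Theorem \ref{thm1} is complete.

\section{Proofs of Theorems \ref{thm2}--\ref{thm4}}\label{proof2}

\subsection{Proof of Theorem \ref{thm2}}
We combine Theorem \ref{thm1} with \eqref{old}. By \eqref{eta} and \eqref{eq}, replacing $e_q(s)$ by $\omega(q)q^{2-4s}$ in \eqref{main} costs $O(q^{-1+\varepsilon})$. This remains true at a pole of $D_\ell$, since there $\omega=1$, $s=1/2$ and the last factor in \eqref{eq} vanishes. Hence $E_\ell=\mathcal{M}^\vee_{\ell,q}(s;\hh_k)+O(\ell^\varepsilon q^{-1/2})$, and we apply \eqref{dualbound}.

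\subsection{Proof of Theorem \ref{thm3}}
Let $\hh=\sum_ku((k-1)/K)\hh_k$. By Theorem \ref{thm1} and the linearity of $\mathcal{R}_1$, the sum to be estimated is $\mathcal{M}^\vee_{1,1}(1/2;\hh)$. We need \eqref{adm} uniformly in $K$. For bounded $x$, the power series of $J_{k-1}$ gives $x^jH^{(j)}(x)\ll x^3$. For large $x$, Bessel's integral gives
$$H(x)=2\pi i\int_{\R/\Z}Z(t)e(2x\cos2\pi t)\,dt,\qquad Z(t)=\sum_{n\text{ odd}}u(n/K)e(nt).$$
We have $Z(t+1/2)=-Z(t)$, and $Z^{(j)}(t)\ll_{j,C}K^{1+j}(1+K|t|)^{-C}$ for $|t|\leq1/3$ by Poisson summation. We split the circle smoothly into neighbourhoods of $0$ and $1/2$, translate the second to $0$, and substitute $\tau=2K\sin\pi t$. This gives
$$H(x)=\sum_\pm e(\pm2x)\int_\R G_\pm(\tau)e(\mp xK^{-2}\tau^2)\,d\tau,$$
where $G_\pm$ lie in a bounded subset of the Schwartz space. Hence $x^jH_\pm^{(j)}(x)\ll_j\min(x^{1/2},K)$.

In \eqref{sizes} we now have $\|v\|\ll X^{-3/4}\min(X^{1/4},K)$ for $X>X_0$, and $\|v\|\ll X$ for $X\leq X_0$. The argument of Section \ref{cuspcase} yields
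$$\mathcal{M}^\vee_{1,1}(1/2;\hh)\ll1+\sum_{X\in2^{\N}}X^{-1/4+\vartheta/2+\varepsilon}\min(X^{1/4},K)\ll K^{2\vartheta+\varepsilon}.$$
Here $\vartheta$ refers only to the archimedean components of the spectrum of level $N$. If $N=1$ there are no exceptional eigenvalues, and we may take $\vartheta=0$.

\subsection{Proof of Theorem \ref{thm4}}
Write $D_1(s,\Pi)=r/(s-1/2)+c+O(|s-1/2|)$, where $(r,c)\neq(0,0)$. Since the root number is $+1$, the main term of Theorem \ref{thm2} at $s=1/2$ is
$$M_\ell=\eta_\ell(\tfrac12)M_1+2r\eta_\ell'(\tfrac12),\qquad M_1=2c+r\Big(4\log q-\frac{\gamma_k'}{\gamma_k}(\tfrac12)\Big).$$
In particular $|M_1|\gg1$ for large $q$.

Let $R=q^{(1-2\vartheta)/3-\delta}$ for a small fixed $\delta>0$, and let $n\asymp R/\log R$ be the number of primes in $(R,2R]$. Consider the $n\times n$ matrix $\mathsf{M}$ indexed by these primes with entries
$$\mathsf{M}(p_1,p_2)=\sumh_{f\in\mathcal{B}_k^*(q)}L(\tfrac12,\Pi\times f)\lambda_f(p_1)\lambda_f(p_2).$$
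Its rank is at most the number of $f$ with $L(1/2,\Pi\times f)\neq0$. The matrix $\mathsf{M}_0$ with entries $\eta_{p_1}\eta_{p_2}M_1+2r(\eta_{p_1}\eta_{p_2})'$, evaluated at $s=1/2$, has rank at most $2$. For $p_1\neq p_2$ its entry is $M_{p_1p_2}$.

Using $\lambda_f(p)^2=1+\lambda_f(p^2)$, we write $\mathsf{M}-\mathsf{M}_0=M_1(I+\Xi)$. By Theorem \ref{thm2} and \eqref{eta}, the Hilbert--Schmidt norm of $\Xi$ satisfies
$$\|\Xi\|^2\ll nR^{4\theta-2+\varepsilon}+n|E_1|^2+\sum_{\ell\leq4R^2,\ (\ell,q)=1}|E_\ell|^2\ll o(n)+R^4q^{-1+2\vartheta+\varepsilon}=o(n).$$
The kernel of $I+\Xi$ has dimension at most $\|\Xi\|^2$. Hence $\mathsf{M}$ has rank at least $n-o(n)$, and the theorem follows.

\end{document}
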